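\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\GG}{\mathbf G}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title[Schlesinger equations with many poles]{On the Irreducibility and Algebraic Independence of Solutions of the Schlesinger Equations with Many Poles.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schlesinger equations $S_{(n,m)}$ for $m\times m$ matrices when the number of poles is large compared with $m$. We prove that \emph{every} solution with projectively dense monodromy group and no scalar monodromy matrices is irreducible: it cannot be expressed through classical functions, equations of lower order, and solutions of systems $S_{(n',m')}$ with $n'<n$ or $m'<m$. Neither the exponents nor the initial data are assumed generic. For non-resonant exponents each such solution has maximal transcendence degree, and solutions with inequivalent monodromy are algebraically independent. A version for arbitrary monodromy groups restricts the classical solutions in every rank. The proofs rest on a density theorem for braid group orbits in semisimple groups.
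\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

The Schlesinger system $S_{(n,m)}$ consists of the equations
\begin{equation}\label{sch}
\frac{\partial A_i}{\partial u_j}=\frac{[A_i,A_j]}{u_i-u_j}\quad(i\ne j),\qquad
\frac{\partial A_i}{\partial u_i}=-\sum_{j\ne i}\frac{[A_i,A_j]}{u_i-u_j}
\end{equation}
for $n$ matrices of size $m$. Along a solution, the Fuchsian system
\begin{equation}\label{fuchs}
\frac{d\Phi}{dz}=\sum_{i=1}^n\frac{A_i(u)}{z-u_i}\,\Phi
\end{equation}
has constant monodromy matrices $M_1,\dots,M_n,M_\infty$. We put $A_\infty=-\sum A_i$. The case $m=2$ gives the sixth Painlev\'e equation and the Garnier systems.

Dubrovin and Mazzocco \cite{DM} asked which solutions of $S_{(n,m)}$ can be expressed through solutions of smaller systems, and which through classical functions. They established two mechanisms of reduction. An invariant subspace of the monodromy group lowers $m$, and a scalar monodromy matrix lowers $n$. They left open whether there are others, and predicted that a generic solution admits no reduction.

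A statement about generic solutions does not decide the nature of any given one, and the results on individual solutions that we know of concern mainly $m=2$. For Painlev\'e VI, irreducibility was proved by Watanabe \cite{Wat} and, through the dynamics of the braid group, by Cantat and Loray \cite{CL}. Its algebraic solutions were classified in \cite{LT}. Algebraic relations between Painlev\'e transcendents were studied by Nagloo and Pillay \cite{NP}, and classical solutions of the Garnier systems by Mazzocco \cite{Maz}. By the work of Lam, Landesman and Litt \cite{LLL} and of Bronstein and Maret \cite{BM}, a Zariski dense tuple in $SL_2$ with finite braid orbit has at most six non-scalar entries. Orbit closures for $SL_2$ are studied in \cite{GT}. In higher rank there are results on generic orbits \cite{PX,Ban}, and on finite orbits for surfaces of large genus \cite{LL}. See \cite{Litt} for a survey.

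Here we treat \emph{all} solutions in arbitrary rank $m$, provided that the number of poles is large in terms of $m$ alone.

Let us say what it means to express a solution through other functions. Let $v$ be a finite set of additional independent variables. A \emph{tower} is a chain
$$\C(u,v)=L_0\subset L_1\subset\dots\subset L_r$$
of differential fields of meromorphic functions on some domain. We consider the following kinds of steps $L\subset L'$.

\smallskip
\noindent$(\mathrm A_d)$ The transcendence degree of $L'$ over $L$ is less than $d$.

\noindent$(\mathrm B)$ $L'$ is generated over $L$ by a fundamental matrix of a linear Pfaffian system. More generally, $L'$ may be any strongly normal extension \cite{Kol}, which allows substitution into abelian functions.

\noindent$(\mathrm C_i)$ $L'$ is generated over $L$ by a solution of a Schlesinger system of any size, whose independent variables are some of the $u,v$, not including $u_i$.

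\noindent$(\mathrm D_m)$ $L'$ is generated over $L$ by a solution of a Schlesinger system of size less than $m$, whose independent variables are any of the $u,v$.
\smallskip

A solution \emph{belongs to} a tower if its matrix entries lie in $L_r$. It is \emph{classical} (cf.\ \cite{Um}) if it belongs to a tower with steps $(\mathrm A_1)$ and $(\mathrm B)$.

\begin{thm}\label{main}
For every $m\ge2$ there is a number $N(m)$ with the following property. Consider any solution of $S_{(n,m)}$ whose monodromy group has Zariski dense image in $PGL_m$, and such that at least $N(m)$ of the matrices $M_1,\dots,M_n,M_\infty$ are not scalar. Put
$$d=\sum_{i=1,\dots,n,\infty}\dim(\text{conjugacy class of }M_i)-2(m^2-1).$$
Then the solution belongs to no tower made of steps $(\mathrm A_d)$, $(\mathrm B)$, $(\mathrm D_m)$, and steps $(\mathrm C_i)$ with $M_i$ not scalar.
\end{thm}

In particular, let $n\ge N(m)$, let the monodromy be dense, and let no $M_i$ be scalar. Then the solution lies in no admissible extension, in the sense of \cite{DM}, of a composite of fields of solutions of systems $S_{(n',m')}$ with $n'<n$ or $m'<m$. So for large $n$ a reduction can only come from a non-dense monodromy group or from a scalar monodromy matrix.

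We can also describe the algebraic dependences among such solutions. Call a solution \emph{non-resonant} if no $A_i$, $i=1,\dots,n,\infty$, has two eigenvalues differing by a non-zero integer. Then $d$ is the dimension of the reduced phase space. The \emph{trace field} $\mathcal T$ of a solution is the differential field generated over $\C(u)$ by the traces of all products of the $A_i$.

\begin{thm}\label{relations}
For non-resonant solutions satisfying the hypotheses of Theorem \ref{main}, the following holds.

(i) $\trdeg\mathcal T/\C(u)=d$.

(ii) For every differential field $L\supset\C(u)$ of meromorphic functions, the number $\trdeg L\mathcal T/L$ is either $0$ or $d$.

(iii) Take $k$ such solutions of $S_{(n,m)}$ on a common domain. The composite of their trace fields has transcendence degree $kd$ over $\C(u)$ if and only if no two of their projective monodromy representations are isomorphic or dual to each other.
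\end{thm}

Now let the monodromy group be arbitrary. Denote by $\GG$ its Zariski closure and by $\mathfrak r$ the radical of $\Lie\GG$.

\begin{thm}\label{general}
Consider any solution of $S_{(n,m)}$, and a minimal non-zero $\GG$-stable ideal $\g$ of $\Lie\GG/\mathfrak r$. Suppose that at least $N(m)$ of the $M_i$ act non-trivially on $\g$, and put
$$d=\sum_{i=1,\dots,n,\infty}\rk\,(\Ad M_i-1)|_{\g}-2\dim\g .$$
Then the solution belongs to no tower made of steps $(\mathrm A_d)$, $(\mathrm B)$, and steps $(\mathrm C_i)$ with $M_i$ acting non-trivially on $\g$.
\end{thm}

\begin{cor}\label{classical}
For a classical solution of $S_{(n,m)}$, all but at most $mN(m)$ of the $M_i$ lie in a virtually solvable normal subgroup of the monodromy group. If the identity component $\GG^\circ$ acts irreducibly on $\C^m$, then all but at most $mN(m)$ of the $M_i$ are scalar.
\end{cor}

The main ingredient is a theorem on the braid group $B_n$ and the pure braid group $P_n$. They act on $n$-tuples in any group by the moves
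$$(h_i,h_{i+1})\mapsto(h_ih_{i+1}h_i^{-1},h_i).$$
Call an algebraic group $G$ \emph{adjoint} if its Lie algebra $\g\neq0$ is semisimple and $G$ acts faithfully on $\g$. It need not be connected. Its \emph{factors} are its minimal connected normal subgroups, that is, the products of the simple normal subgroups of $G^\circ$ in one $G$-orbit. A subset or a tuple in $G$ is \emph{large} if the Zariski closure of the group it generates contains $G^\circ$. A tuple is \emph{$N$-rich} if it generates a Zariski dense subgroup of $G$ and, for each factor, at least $N$ of its entries do not centralize that factor.

For a large tuple $h$, consider the variety
$$\{h'\in G^n\ \text{large}:\ h'_i\ \text{is $G^\circ$-conjugate to}\ h_i,\quad h'_1\cdots h'_n=h_1\cdots h_n\},$$
and let $X(h)$ be its connected component through $h$.

\begin{thm}\label{orbits}
For every adjoint group $G$ there is $N$ such that, for every $N$-rich tuple $h$, the Zariski closure of $P_n\cdot h$ contains $X(h)$.
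\end{thm}

This is an analogue for semisimple groups of the Conway--Parker theorem for finite groups (see \cite{FV}). Note that $N$ does not depend on the conjugacy classes, in particular not on the orders of the entries.

The proofs proceed as follows. In Section 2 we show, by letting poles collide, that every algebraic variety invariant under (\ref{sch}) is also invariant under certain twist flows of Goldman \cite{Gol}. This holds for all $n$ and $m$. In Section 3 we prove Theorem \ref{orbits} by showing that these flows span all directions. We then show that they can move one representation while keeping several others fixed. In Section 4 we deduce algebraic independence, and from it irreducibility. That independence of solutions implies a statement like Theorem \ref{relations}(ii) is an idea from model theory, see \cite{FJM}.

To conclude, let us state what is not proved here. Our argument gives no useful estimate of $N(m)$, and we do not classify the reductions when there are fewer poles. Some bound is necessary, and we show in Section \ref{example} that $N(m)\ge m+2$.

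\section{Invariant varieties of the Schlesinger equations.}

In this section we fix the notation and relate algebraic properties of a solution to its monodromy. A property holds at a \emph{very general} point if it holds outside countably many proper closed algebraic (or analytic) subsets.

\subsection{Normalized systems.}\label{norm}

We first move the pole at infinity to a finite position. Shrink the domain so that all $u_i\ne0$. Choose $\Phi$ with $d\Phi\,\Phi^{-1}=\sum A_i\,d\log(z-u_i)$, the differential being taken in $z$ and $u$. Introduce a new variable $b$, and put
$$g=\Phi(0;u),\quad \tilde A_i=g^{-1}A_ig,\quad \tilde z=b+1/z,\quad\tilde u_i=b+1/u_i,\quad\tilde u_\infty=b.$$
Since $(z-u_i)/u_i=-(\tilde z-\tilde u_i)/(\tilde z-\tilde u_\infty)$, the matrix $\tilde\Phi=g^{-1}\Phi$ satisfies
$$d\tilde\Phi\,\tilde\Phi^{-1}=\sum_{i=1,\dots,n,\infty}\tilde A_i\,d\log(\tilde z-\tilde u_i).$$
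So the $\tilde A_i$ solve $S_{(n+1,m)}$ and have sum zero. We call such solutions \emph{normalized}. The monodromy and the traces have not changed, and $\C(\tilde u)=\C(u,b)$. Moreover
$$dg=\Big(\sum_{i=1}^n A_i\,d\log u_i\Big)g=g\Big(\sum_{i=1}^n\tilde A_i\,d\log u_i\Big).$$
Hence, over $\C(u,b)$, each of the two solutions is obtained from the other by a step $(\mathrm B)$. A variable on which a solution does not depend is treated as a pole with residue zero.

From now on solutions are normalized, and $u_1,\dots,u_n$ denote all the variables. The equations (\ref{sch}) define commuting vector fields on
$$\mathcal P=\Big\{(u,A):\ u_i\ne u_j,\ \sum A_i=0\Big\}.$$
A closed subvariety of $\mathcal P$ is \emph{invariant} if these fields are tangent to it. The algebraic relations satisfied by a solution define an irreducible invariant variety, which we call its \emph{locus}. This also makes sense for solutions in an abstract differential field containing $\C(u)$. Several solutions are regarded as one block diagonal solution.

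At a point of $\mathcal P$ we normalize $\Phi(\infty)=1$. A choice of loops then gives a monodromy tuple $M=(M_1,\dots,M_n)$ with $M_1\cdots M_n=1$. It is a multivalued holomorphic function on $\mathcal P$, constant along solutions. Its branches differ by the action of $P_n$.

\begin{lm}\label{constr}
Let $H,H'$ be algebraic subgroups of $GL_m$.

(i) The points of $\mathcal P$ whose monodromy group lies in $cHc^{-1}$ for some $c\in H'$ form a countable union of constructible sets.

(ii) If a solution has monodromy group in $H$, so does every point of its locus.
\end{lm}

\begin{proof}
By Chevalley's theorem, $H$ is the stabilizer of a line $\ell$ in a representation $V$ of $GL_m$. The monodromy preserves $c\ell$ if and only if the line $\Phi(z)c\ell$ is single valued. The singularities being regular, this line is then rational in $z$. So the condition in (i) says that there is a $V$-valued polynomial $p(z)$, whose leading coefficient spans a line in $H'\ell$, such that
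$$\Big(p'-\sum\frac{A_i}{z-u_i}\,p\Big)\wedge p=0.$$
For each degree of $p$ this is a constructible condition.

For (ii) take $H'=1$. The set in (i) is then closed in the classical topology, so it is a countable union of closed subvarieties. By Baire's theorem one of them contains the solution.
\end{proof}

\subsection{Twists and the collision of poles.}

For an element $x$ of a linear algebraic group, let $D(x)$ be the identity component of the Zariski closure of the group generated by $x$.

Let $\gamma$ be a simple closed curve in the punctured plane, and $h$ a tuple. After a braid, $\gamma$ encloses the first $k$ punctures and has monodromy $h_\gamma=h_1\cdots h_k$. For $c$ commuting with $h_\gamma$, the \emph{twist} of $h$ by $c$ along $\gamma$ conjugates these $k$ entries by $c$ and fixes the others. The derivatives of the twists at $c=1$, in the directions $\Lie D(h_\gamma)$, will be called \emph{twist vectors} at $h$. The twists by powers of $h_\gamma$ are given by pure braids. Hence the twists by $D(h_\gamma)$ lie in the Zariski closure of $P_n\cdot h$.

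For a set of indices $S$ there is a braid that brings the entries $h_i$, $i\in S$, to the front, unchanged and in their order. So their ordered product $h_S$ is the monodromy of a simple closed curve $\gamma_S$.

\begin{thm}\label{twist}
Let $Z\subset\mathcal P$ be invariant, let $(u,A)\in Z$, and let $\gamma$ be a simple closed curve. For $c\in D(M_\gamma)$ near $1$ there is a point $(u,A^c)\in Z$, holomorphic in $c$ and equal to $(u,A)$ for $c=1$, whose monodromy is the twist of $M$ by $c$. If $A$ is block diagonal and $c$ is the identity in some block, then that block of $A$ is unchanged.
\end{thm}

The proof uses expansions of the kind found by Jimbo \cite{Jim} (see also \cite{Vyu}), obtained by a Fredholm gluing close to that of Gavrylenko and Lisovyy \cite{GL}. We need them without any assumption on $M_\gamma$.

\begin{proof}
The matrix $\Phi c\Phi^{-1}$ is single valued on $\gamma$. For $c$ near $1$ it has a unique factorization $R_+^{-1}R_-$, where $R_+$ and $R_-$ are holomorphic and invertible outside and inside $\gamma$ respectively, and $R_+(\infty)=1$. Put $\Phi^c=R_+\Phi$ outside and $\Phi^c=R_-\Phi c^{-1}$ inside. This solves a Fuchsian system with the twisted monodromy and with residues $A_i^c=R_\pm(u_i)A_iR_\pm(u_i)^{-1}$. The assertion about blocks is clear.

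Let $A(u)$ be the solution through the given point, and let $P$ be a polynomial vanishing on $Z$. We must show that $P(u,A^c(u))=0$. The solution is meromorphic on the universal cover of the configuration space \cite{Mal,Miw}. By analytic continuation in $(u,c)$ along a path avoiding its poles, it suffices to prove the identity for $u$ in some open subset of this cover. So we may assume that $\gamma$ is the unit circle.

Fix such a $u$. Choose a rational number $a$ and a matrix $\Lambda$, polynomial in $M_\gamma$, such that $e^{2\pi i\Lambda}=M_\gamma$ and the eigenvalues of $\Lambda$ have real parts in $(a,a+1)$. Near the circle, $\Phi(z;u)=\Psi(z)z^\Lambda$ with $\Psi$ single valued. Let $u(\varepsilon)$ be obtained by multiplying the inner poles by $\varepsilon$. For $\varepsilon<1$ near $1$ and $c$ near $1$, put
$$Y(z)=\Phi^c(z;u(\varepsilon))z^{-\Lambda}=\sum_{k\in\mathbb Z}y_kz^k\quad(\varepsilon\le|z|\le1),\qquad
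\alpha=c\,\varepsilon^{\Lambda-a},\quad\beta=\varepsilon\alpha^{-1}.$$
Recall that $\partial_{u_i}\Phi=-A_i\Phi/(z-u_i)$. So the logarithmic $\varepsilon$-derivative of $\Phi(z;u(\varepsilon))$ is holomorphic for $|z|\ge1$, and that of $\Phi(\varepsilon z;u(\varepsilon))$ is holomorphic for $|z|\le1$. Therefore
$$Y_+(z)=Y(z)\Psi(z)^{-1},\qquad Y_-(z)=Y(\varepsilon z)\,\alpha\,\Psi(z)^{-1}$$
extend holomorphically and invertibly to $|z|\ge1$ and $|z|\le1$ respectively, with $Y_+(\infty)=1$. Also $A^c_i(u(\varepsilon))=Y_\pm(u_i)A_i(u)Y_\pm(u_i)^{-1}$.

Put $x_k=y_k$ for $k\ge0$ and $x_k=\varepsilon^ky_k\alpha$ for $k<0$. Let $\Pi_{\ge0}$ and $\Pi_{<0}$ be the projections onto non-negative and negative Fourier modes. Then
\begin{align*}
\Pi_{\ge0}\Big[\Big(\sum_{k\ge0}x_kz^k+\sum_{k<0}\varepsilon^{|k|-1}x_k\beta z^k\Big)\Psi^{-1}\Big]&=1,\\
\Pi_{<0}\Big[\Big(\sum_{k\ge0}\varepsilon^kx_k\alpha z^k+\sum_{k<0}x_kz^k\Big)\Psi^{-1}\Big]&=0.
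\end{align*}
This is a linear equation for $x=\sum x_kz^k$ in $L^2$ of the circle. Now regard $\varepsilon,\alpha,\beta$ as independent variables in $\Omega=\{|\varepsilon|<1\}\times Mat_m\times Mat_m$. The operator on the left is holomorphic on $\Omega$, and differs from multiplication by $\Psi^{-1}$ by a compact operator.

At the parameter values considered above the operator is injective. Indeed, an element of its kernel gives a matrix $\hat Y$ on the annulus such that $\hat YY^{-1}$ extends holomorphically to the sphere and vanishes at infinity. By the analytic Fredholm theorem, $x$ is meromorphic on $\Omega$. Fix $\varepsilon_0<1$ near $1$. Since $\Omega$ is Stein, we obtain
$$P\big(u(\varepsilon),A^c(u(\varepsilon))\big)=f(\varepsilon,\alpha,\beta)/f_1(\varepsilon,\alpha,\beta)$$
for $(\varepsilon,c)$ near $(\varepsilon_0,1)$, with $f,f_1$ holomorphic on $\Omega$ and $f_1\neq0$ at these points.

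Consider the linear flow
$$\ell_\tau(\varepsilon,\alpha,\beta)=(e^\tau\varepsilon,\ \alpha e^{\tau(\Lambda-a)},\ \beta e^{\tau(1+a-\Lambda)})$$
and the points $q_c=(1,c,c^{-1})$. Our parameter values are $\ell_{\log\varepsilon}q_c$. As $P$ vanishes on the solution, $f(\ell_\tau q_1)=0$ for all $\tau$ with $\Re\tau<0$.

All exponents of the flow have positive real part. Take coordinates adapted to its generalized eigenspaces, and write the Taylor series of $f$ at $0$ as $\sum f_\nu$, where $f_\nu$ collects the finitely many monomials of total exponent $\nu$. Then $f_\nu(\ell_\tau q_1)=e^{\nu\tau}p_\nu(\tau)$ with $p_\nu$ a polynomial. Only finitely many $\nu$ have real part below a given bound. So $\sum e^{\nu\tau}p_\nu(\tau)$ is an asymptotic expansion of zero as $\tau\to-\infty$, and every $p_\nu$ vanishes.

If $l$ and $la$ are integers, then $\ell_{\tau+2\pi il}\,q_1=\ell_\tau q_c$ with $c=M_\gamma^l$. Thus the regular function $c\mapsto f_\nu(\ell_\tau q_c)$ vanishes on these powers, and hence on $D(M_\gamma)$. Summing over $\nu$, we get $f(\ell_\tau q_c)=0$ for $c\in D(M_\gamma)$ near $1$ and $\tau$ very negative. By analyticity this holds at $\tau=\log\varepsilon_0$. Finally, the points $u(\varepsilon_0)$ fill an open set as $u$ varies.
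\end{proof}

\begin{cor}\label{transfer}
Let $Z$ be an irreducible invariant variety with monodromy in an algebraic group $\mathbf H$, and let $\pi:\mathbf H\to H$ be a homomorphism of algebraic groups. Let $\mu=\pi(M)$, defined near a smooth point of $Z$, and let $Y\subset H^n$ be the Zariski closure of its image. Then $Y$ is irreducible and invariant under a subgroup of finite index in $P_n$. Every twist vector at $\mu(p)$ is the image of a vector tangent to $Z$ at $p$ on which $du=0$.
\end{cor}

\begin{proof}
The closure of the holomorphic image of a ball is irreducible, and is unchanged by analytic continuation. The smooth locus of $Z$ dominates the configuration space, so the image of its fundamental group has finite index in $P_n$. The last statement follows from Theorem \ref{twist}, since $\pi(D(x))=D(\pi(x))$.
\end{proof}

Note that $\mu$ sends very general points of $Z$ to very general points of $Y$.

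\section{Orbits of the braid group.}

Throughout this section $G$ is an adjoint group, and $\z(x)=\ker(\Ad x-1)\subset\g$. Orthogonality refers to the Killing form, so that $\z(x)^\perp=(\Ad x-1)\g$. A \emph{block} of a tuple is a sequence of consecutive entries. A \emph{word} in a sequence of blocks is an ordered product of entries, at most one from each block.

\subsection{Large blocks.}

\begin{lm}\label{coset}
Let $Q$ be a connected component of $G$, and $Q^{reg}$ the open subset where $\dim\z(x)$ is minimal. Then $Q$ contains an element $\sigma$ of finite order with $\z(\sigma)$ semisimple. A very general $x\in Q$ is semisimple and has $\Lie D(x)=\z(x)$. The spaces $\z(x)$, for $x$ in any dense subset of $Q^{reg}$, span $\g$.
\end{lm}

\begin{proof}
Take for $\sigma$ the element of $Q$ preserving a pinning of $\g$ with Cartan subalgebra $\mathfrak t$. Then $\z(\sigma)$ is semisimple with Cartan subalgebra $\mathfrak t^\sigma$, and $\mathfrak t^\sigma$ contains a regular element of $\g$ (see \cite{St}). Let $T$ be the torus with Lie algebra $\mathfrak t^\sigma$. For very general $t\in T$, the element $\sigma t$ generates a dense subgroup of $\langle\sigma\rangle T$, so $\z(\sigma t)=\mathfrak t^\sigma$. The map $(g,t)\mapsto g\sigma tg^{-1}$ from $G^\circ\times T$ to $Q$ is submersive at such points, which gives the second assertion. The $\z(x)$ form a vector bundle over $Q^{reg}$. So their span over a dense subset equals their span over $Q^{reg}$, and this is an ideal containing a regular element.
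\end{proof}

\begin{lm}\label{test}
There is a $G$-module $W$ such that a subset of $G$ is large if and only if the algebra it generates in $\operatorname{End}W$ contains the image of $G^\circ$. Largeness of a tuple is a Zariski open condition.
\end{lm}

\begin{proof}
By Jordan's theorem, there is $J$ such that every finite linear group of degree at most $\dim\g$ has an abelian subgroup of index at most $J$. Put $W=\g\oplus\operatorname{Sym}^J\g$. The condition is clearly necessary.

Suppose it holds, and let $L$ be the closure of the group generated by the subset. Every $L$-stable subspace of $W$ is $G^\circ$-stable. In particular $\Lie L$ is an ideal. On the complementary ideal $\mathfrak b$, the group $L$ acts through a finite quotient. So $\operatorname{Sym}^J\mathfrak b$ is a sum of $L$-stable subspaces of dimension at most $J$. If $\mathfrak b\ne0$, it contains an irreducible $G^\circ$-module of dimension at least $2J+1$, a contradiction.

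On a component of $G^n$, the criterion says that the generated algebra has the same dimension as the algebra generated by $G^\circ$ and the components of the entries. This is an open condition.
\end{proof}

\begin{lm}\label{blocks}
For every $K$ there is $N$ such that every $N$-rich tuple is braid equivalent to a tuple beginning with $K$ large blocks.
\end{lm}

\begin{proof}
We only consider blocks that contain, for each factor of $G$, an entry not centralizing it. If $N$ is big, we can arrange that the tuple begins with as many such blocks as we wish. Call the dimension of the algebra generated by a block in $\operatorname{End}W$ its \emph{level}. Levels are bounded, so it suffices to prove the following claim for $L\ge K$. \emph{If the tuple begins with $2L^2$ blocks of level $\ge j$, it is equivalent to one beginning with $K$ large blocks, or with $L$ blocks of level $\ge j+1$.}

Divide the blocks into $L$ consecutive groups of $2L$. If each group contains two blocks with different algebras, merge each group into one block. Otherwise some group $B_1,\dots,B_{2L}$ has a common algebra $\mathcal A$, and we bring this group to the front.

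If $G$ normalizes $\mathcal A$, then the elements of $G$ with image in $\mathcal A$ form a closed normal subgroup. It centralizes no factor, so it contains every factor. Then the $B_i$ are large by Lemma \ref{test}.

If not, one of the remaining entries, say $a$, does not normalize $\mathcal A$. Move $a$ unchanged to the left of $B_{L+1}$. This replaces $B_{L+i}$ by $B_i'=a^{-1}B_{L+i}a$. Move the blocks $B_i'$ unchanged to the left of $a$. Then, for $i=1,\dots,L$, move $B'_i$ next to $B_i$, keeping $B_1,\dots,B_L$ unchanged. This conjugates $B'_i$ by an element of $\mathcal A$. Each of the $L$ merged blocks generates an algebra containing $\mathcal A$ and $a^{-1}\mathcal Aa\neq\mathcal A$.
\end{proof}

\subsection{Mobile blocks.}

A priori all simple closed curves could have monodromy of finite order, and then there would be no twist vectors. The next two lemmata exclude this. The first is a variant of the escape from subvarieties of \cite{EMO}. The second exploits relations among roots of unity, as do \cite{DM0,LT} in rank two.

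\begin{lm}\label{escape}
Let $U$ be a finite dimensional space of regular functions on a linear algebraic group, stable under right translations. Let $X_1,\dots,X_K$ be subsets containing $1$, with $K>\dim U$. Then there is $j$ such that every $f\in U$ vanishing on $X_1\cdots X_K$ vanishes on the closed subgroup generated by $X_j$.
\end{lm}

\begin{proof}
Let $U_j$ be the space of $f\in U$ vanishing on $X_1\cdots X_j$, and $U_0$ the space of those vanishing at $1$. These spaces decrease, so $U_{j-1}=U_j$ for some $j$. If $f\in U_j$ and $x\in X_j$, then $f(\,\cdot\,x)\in U_{j-1}=U_j$. So $U_j$ is stable under the closed subgroup generated by $X_j$, and its elements vanish at $1$.
\end{proof}

Any finite set of regular functions lies in a finite dimensional space stable under left and right translations. We shall take for $X_j$ the entries of a large block together with $1$.

\begin{lm}\label{torsion}
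Let $H$ be a connected simple adjoint group and $k=2\dim H+2$. The tuples $(x_1,\dots,x_k)$ for which all $x_ax_b$, $a<b$, have finite order are not Zariski dense in $H^k$.
\end{lm}

\begin{proof}
For each pair choose a non-constant eigenvalue $\lambda_{ab}$ of $\Ad(x_ax_b)$. These define a morphism from an irreducible finite cover of $H^k$ to a torus of dimension $\binom k2>\dim H^k$. If the lemma fails, torsion points are dense in the closure of the image. By Laurent's theorem \cite{Lau}, an irreducible subvariety of a torus with dense torsion points is a coset of a subtorus. So some non-trivial monomial in the $\lambda_{ab}$ is constant.

Let $\lambda_{ab}=\lambda(x_ax_b)$ occur in it, and fix the other variables at general values. Then locally $\log\lambda(x_ax_b)=\varphi(x_a)+\psi(x_b)$. Hence $d\log\lambda$ is locally a closed left invariant form on $H$. Such a form vanishes, because $\Lie H$ is perfect. So $\lambda$ is constant, a contradiction.
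\end{proof}

A \emph{family} of a block is a smooth irreducible locally closed subvariety $V$ of the closure of its braid orbit, such that $V$ contains a point of the orbit and each entry stays in one $G^\circ$-conjugacy class on $V$. A product of families of adjacent blocks is a family of their union. A block is \emph{mobile} if there are a family $V$, a set of indices $S$ and a component $Q$ of $G$ with the following property: $h\mapsto h_S$ maps $V$ to $Q$, and is submersive at some point over each point of $Q$.

\begin{lm}\label{mobile}
There is $K$, depending only on $G$, such that the union of any $K$ consecutive large blocks is mobile.
\end{lm}

\begin{proof}
Below, ``enough'' means a number depending only on $G$.

\emph{Step 1. Let $H$ be a simple normal subgroup of $G^\circ$. A union of enough large blocks has a family on which some $h_S$ lies in $G^\circ$ and has non-constant $H$-component.}

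By Lemma \ref{torsion} there is a non-empty open set $O\subset(G^\circ)^k$ with the following properties. For $x\in O$, some $x_ax_b$, $a<b$, has $H$-component of infinite order, and no two of the $x_a$ fix a common non-zero vector of $\Lie H$. Take a regular function $f\ne0$ on $G^k$ vanishing outside $O$, and a point where $f\neq0$. Divide the blocks into $k$ groups. The functions obtained from $f$ by fixing all variables but one span a finite dimensional space. So by Lemma \ref{escape} we can replace, one at a time, the $a$-th coordinate of our point by a word $x_a$ in the $a$-th group, keeping $f\ne0$. Then $x\in O$.

Choose $a<b$ as above, bring the entries forming $x_a$ and $x_b$ to the front, and twist them by $D(x_ax_b)$. This gives a family. The projection of $D(x_ax_b)$ to $H$ has positive dimension, so it moves the $H$-component of $x_a$ or of $x_b$.

\emph{Step 2. A union of enough large blocks has a family on which some $h_S$ dominates a component of $G$.}

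Suppose we have a family for which the closure $P$ of the image of $h_S$ has dimension less than $\dim G$. The Lie algebra $\mathfrak p$ of $\{g\in G^\circ:Pg=P\}$ fails to contain $\Lie H$ for some simple normal subgroup $H$ of $G^\circ$. Append enough large blocks, and after them a family from Step 1 for $H$, with image $P'$. At a general point $x\in P'$ there is a tangent vector $\xi x$ such that $\xi$ has non-zero component in $\Lie H$. Then $\Ad(G^\circ)\xi\not\subset\mathfrak p$. By Lemma \ref{escape}, applied to the matrix coefficients of $\Ad$, some word $w$ in the middle blocks has $\Ad(w)\xi\notin\mathfrak p$.

We claim that $\dim PwP'>\dim P$. Otherwise $Pwx'=Pwx$ for all $x'\in P'$, so $wx'x^{-1}w^{-1}$ stabilizes $P$, and $\Ad(w)\xi\in\mathfrak p$. The set $PwP'$ is again, up to closure, the image of an ordered product on a family. Repeating at most $\dim G$ times proves Step 2.

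\emph{Step 3.} Take two adjacent families as in Step 2. Their maps are submersive over dense open subsets $O_1\subset Q_1$ and $O_2\subset Q_2$ of components. Since $O_1O_2=Q_1Q_2$, the product family has the required property.
\end{proof}

\subsection{Density of the orbits.}

Let $h$ be large. It fixes no non-zero vector of $\g$, so the product map on the product of the conjugacy classes is submersive at $h$. Hence $X(h)$ is smooth and irreducible, and
\begin{equation}\label{dimX}
\dim X(h)=\sum_i\rk(\Ad h_i-1)-\dim\g .
\end{equation}
A braid $\beta$ maps $X(h)$ isomorphically onto $X(\beta h)$. Only finitely many varieties arise in this way, so $X(h)$ is preserved by a subgroup of finite index in $P_n$.

We recall the homological description of twists (cf.\ \cite{Gol}). Let $\Sigma$ be the disc with $n$ holes, with base point $*$ on the outer boundary. Regard $\g$ as a local system on $\Sigma$ by means of $h$. The tangent space $T_hG^n$ is the space of cocycles $Z^1(\pi_1\Sigma,\g)=H^1(\Sigma,*;\g)$. Poincar\'e duality gives a map
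$$\iota:\ H_1(\Sigma;\g)\simeq H^1(\Sigma,\partial\Sigma;\g)\longrightarrow H^1(\Sigma,*;\g).$$
For $\xi\in\z(h_\gamma)$, it sends the cycle $\gamma\otimes\xi$, up to sign, to the derivative of the twist in the direction $\xi$. We have $\dim H_1(\Sigma;\g)=(n-1)\dim\g$, and $\ker\iota$ is a quotient of $H^0(\partial\Sigma,*;\g)=\bigoplus\z(h_i)$. Therefore
\begin{equation}\label{rank}
\rk\iota\ge\dim X(h).
\end{equation}

\begin{prop}\label{span}
There is $N$, depending only on $G$, such that every $N$-rich tuple is braid equivalent to a tuple $h$ with the following properties. There are a family $V\subset X(h)$ containing $h$, a finite collection $\mathcal S$ of sets of indices, and a Zariski open set $O\subset G^n$ meeting $V$, such that:

(a) for $S\in\mathcal S$, the map $h'\mapsto h'_S$ from $V$ to a component $Q$ of $G$ is submersive at some point over each point of $Q$;

(b) every $h'\in O$ is large, and the cycles $\gamma_S\otimes\xi$, with $S\in\mathcal S$ and $\xi\in\z(h'_S)$, span $H_1(\Sigma;\g)$;

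(c) if $h_i\ne1$ and $\Gamma\subset P_n$ has finite index, there are $h'\in V$ and a braid $\nu\in\Gamma$, which becomes trivial when the $i$-th strand is erased, such that no automorphism of $G$ sends $h'$ to $\nu h'$.
\end{prop}

\begin{proof}
Put $\tilde G=\g\rtimes G$. Let $\Xi\subset\tilde G$ be the closure of the set of pairs $(\eta,x)$ such that $x\in Q^{reg}$ for some component $Q$ and $\eta\perp\z(x)$. It is stable under conjugation, and its fibre over $x\in Q^{reg}$ is $\z(x)^\perp$. Let $U$ be a finite dimensional space of functions on $\tilde G$, stable under left and right translations, that contains equations of $\Xi$.

Call a \emph{station} a mobile block followed by $\dim U+1$ large blocks. By Lemmata \ref{blocks} and \ref{mobile}, we may assume that $h$ begins with two stations and one spare large block, and that the two mobile blocks belong to their families. Let $V$ be the product of these two families, the other entries being fixed. For each station let $S_0$ be the set of indices given by its mobile block. Put into $\mathcal S$ all sets consisting of $S_0$, at most one index from each large block of the station, and at most one index outside the station. Then (a) holds. Let $O$ be the set where the large blocks just listed remain large and each $h'_S$ lies in some $Q^{reg}$.

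To prove (b), let $v$ be a cocycle with $v(\gamma_S)\perp\z(h'_S)$ for all $S\in\mathcal S$. By duality it suffices to show that $v$ is a coboundary. The cocycle lifts $h'$ to a tuple $\tilde h$ in $\tilde G$, and $\tilde h_S\in\Xi$ for all $S\in\mathcal S$. Fix a station. Let $p$ be either $\tilde h_{S_0}$, or $\tilde h_i\tilde h_{S_0}$ with $i$ outside the station. As $\Xi$ is stable under conjugation, $p\tilde w\in\Xi$ for every word $\tilde w$ in the lifted large blocks of the station. By Lemma \ref{escape}, one of these blocks generates a closed subgroup $L\subset\tilde G$ with $pL\subset\Xi$ for all such $p$.

The group $L^\circ$ maps onto $G^\circ$. By the Levi--Malcev theorem it contains a conjugate of $G^\circ\subset\tilde G$ by an element of $\g$. After subtracting a coboundary from $v$, we may assume $L\supset G^\circ$. Write $p=(\eta,x)$. Then $(\eta,xg)\in\Xi$ for all $g\in G^\circ$, so $\eta=0$ by Lemma \ref{coset}. It follows that $\tilde h_i\in G$ for every $i$ outside the station.

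Thus, for each of the two stations, the original $v$ agrees with a coboundary on the generators outside it. The two coboundaries agree on the spare large block, so they are equal. This proves (b).

For (c), take a station not containing $i$, and bring the entries $S_0\cup\{i\}$ to the front. Let $T'$ and $T$ be the full twists on $S_0\cup\{i\}$ and on $S_0$. Choose $l\ge1$ such that $\nu=(T'T^{-1})^l$ lies in $\Gamma$. This braid becomes trivial when the $i$-th strand is erased. It conjugates $h'_i$ by $x^{\pm l}$, where $x=h'_{S_0\cup\{i\}}$. It fixes the entries not brought to the front, and these include a conjugate of a large block.

An automorphism sending $h'$ to $\nu h'$ is therefore trivial on $G^\circ$, hence on $G$. In that case $h'_i$ centralizes $D(x)$. Let only the mobile block of our station vary, so that $h_i'=h_i$ and $x$ runs over a component of $G$. If (c) failed, Lemma \ref{coset} would give $\Ad h_i=1$, that is $h_i=1$.
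\end{proof}

\noindent{\bf Proof of Theorem \ref{orbits}.}
We may take $h$ as in Proposition \ref{span}. Let $Y$ be an irreducible component of the closure of $B_n\cdot h$ containing $V$, and let $h'\in Y$ be very general. Then $h'\in O$. By (a), each $h'_S$ is very general in its component, so $\Lie D(h'_S)=\z(h'_S)$. The twist vectors at $h'$ are tangent to $Y$, and by (b) they span the image of $\iota$. By (\ref{dimX}), (\ref{rank}) and semicontinuity of rank, $\dim Y\ge\dim X(h')\geq\dim X(h)$.

Let $\Gamma\subset P_n$ be a subgroup of finite index preserving $X(h)$. The closure of $\Gamma\cdot h$ has the same dimension as that of $B_n\cdot h$. So it contains $X(h)$. \qed

\subsection{Several tuples.}

There are finitely many adjoint groups of each dimension. We now fix $N(m)>2m^2$ such that Proposition \ref{span} holds for all adjoint groups of dimension at most $2m^2$, and we say \emph{rich} for $N(m)$-rich. If $h$ is rich, so is every point of $X(h)$. The proof just given therefore shows:
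\begin{equation}\label{minimal}
\text{a subgroup of finite index preserving $X(h)$ has only dense orbits in $X(h)$.}
\end{equation}

Call an adjoint group \emph{minimal} if it has one factor and dimension at most $m^2$. Call tuples $h,h'$ in minimal groups $G,G'$ \emph{isomorphic} if an isomorphism $G\to G'$ sends $h$ to $h'$.

Suppose $h$ and $h'$ are rich and not isomorphic. A non-trivial closed normal subgroup of a minimal group contains the identity component. So by Goursat's lemma the closed subgroup of $G\times G'$ generated by $(h,h')$ contains $G^\circ\times G'^\circ$. It is adjoint, and $(h,h')$ is rich in it. By (\ref{minimal}),
\begin{equation}\label{pair}
\text{for every $\Gamma$ of finite index, the closure of $\Gamma\cdot(h,h')$ contains $X(h)\times X(h')$.}
\end{equation}
We need a statement of this kind for arbitrarily many tuples, without increasing $N(m)$.

\begin{prop}\label{several}
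Let $h$ be a rich tuple in a minimal group $G$, and $X=X(h)$. Let $G_1,\dots,G_r$ be linear algebraic groups, and let $Y\subset X\times G_1^n\times\dots\times G_r^n$ be closed, irreducible, and invariant under a subgroup $\Gamma$ of finite index in $P_n$. Let $Y_j$ be the closure of its projection to $G_j^n$. Suppose that each $j$ is of one of the following types.

(1) $G_j$ is minimal, $Y_j$ is the closure of $X(h')$ for a rich $h'$, and some point of $Y$ projects to a non-isomorphic pair in $X\times X(h')$.

(2) For some $i$ with $h_i\ne1$, the $i$-th entry is identically $1$ on $Y_j$.

(3) $G=PGL_m$ and $G_j=GL_{m'}$ with $m'<m$.

\noindent Then at a very general point of $Y$, the twists that are the identity in $G_1\times\dots\times G_r$ give twist vectors spanning $TX\times0$.
\end{prop}

\begin{proof}
We may take $h$ as in Proposition \ref{span}. By (\ref{minimal}), $Y$ dominates $X$.

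We first show that $Y$ dominates $X\times Y_j$ for $j$ of type (1) or (2). For type (1) this is (\ref{pair}). For type (2), let $\Gamma_i$ be the normal subgroup of $\Gamma$ formed by the braids that become trivial when the $i$-th strand is erased. The union of the graphs of its elements is a $\Gamma$-invariant subset of $X\times X$. It is dense, by Proposition \ref{span}(c) and (\ref{pair}).

It follows that a very general $h''\in X$ has dense $\Gamma_i$-orbit. Indeed, let $k$ be a countable field of definition of $X$, over which $h''$ is generic. A non-trivial equation of the orbit could be taken with coefficients in $k[h'']$, and would give a non-trivial equation of all the graphs. Since $\Gamma_i$ acts trivially on $Y_j$, the dominance follows.

Let $Y'$ be the set of smooth points of $Y$ at which the projections to $X$, and to the smooth locus of $X\times Y_j$ for all $j$ of types (1) and (2), are defined and submersive. Its image in $X$ is non-empty, open and $\Gamma$-invariant. By (\ref{minimal}), this image is all of $X$.

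Fix $S\in\mathcal S$, and let $(x_0,x_1,\dots,x_r)$ be the monodromy of $\gamma_S$, as a function on $Y$. Let $Q$ be the component containing $x_0$, and $\sigma\in Q$ as in Lemma \ref{coset}. By Proposition \ref{span}(a), there is $y\in Y'$ with $x_0(y)=\sigma$ such that $X\to Q$ is submersive at the image of $y$. Near $y$, the fibre $x_0=\sigma$ is smooth and submerses onto each $Y_j$ of type (1) or (2). Moving $y$ in this fibre, we may assume that for these $j$ the eigenvalues of $x_j$ are single valued near $y$. Here eigenvalues are taken in fixed faithful representations: the adjoint one for $G$, and the standard one in type (3).

Let $\Pi$ be the fundamental group of a small neighbourhood of $y$, with the branch locus of all the eigenvalues removed. Let $E_j$ be the multiplicative group generated by the germs of eigenvalues of $x_j$, tensored with $\mathbb Q$. The group $\Pi$ acts on the $E_j$ through a finite quotient. The action is trivial in types (1) and (2). In type (3) it factors through a group of order at most $m'!$.

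Now consider $E_0$. A transversal slice to the conjugacy class of $\sigma$ is given by $\sigma e^\xi$, with $\xi\in\z(\sigma)$ small. On it the eigenvalues have the form $\zeta e^{\chi(\xi)}$, where $\zeta$ is a root of unity, $\chi$ is a weight of $\mathfrak t^\sigma$, and $\xi$ has been conjugated into $\mathfrak t^\sigma$. As $x_0$ is a submersion at $y$, the space $E_0$ is the rational weight space of the semisimple algebra $\z(\sigma)$, and $\Pi$ acts on it through the whole Weyl group. So $E_0$ has no non-zero invariant vector. For $G=PGL_m$ we have $\sigma=1$, and $E_0$ is a faithful irreducible representation of the symmetric group, of order $m!$. In all cases $E_0$ has no constituent in common with any $E_j$, $j\geq1$. Hence
$$E_0\cap(E_1+\dots+E_r)=0 .$$

At a very general point of $Y$, the only multiplicative relations among the eigenvalues are those that hold identically. So there, a monomial in the eigenvalues of $x_0$ which equals a monomial in the other eigenvalues is a root of unity. The closed group generated by the semisimple part of $(x_0,\dots,x_r)$ is defined by these multiplicative relations. Therefore
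$$D(x_0,x_1,\dots,x_r)\supset D(x_0)\times1 .$$
Since $\Lie D(x_0)=\z(x_0)$, we conclude by Proposition \ref{span}(b) and (\ref{rank}).
\end{proof}

\section{Irreducibility of the Schlesinger systems.}

\subsection{The differential field attached to a factor of the monodromy group.}

Consider a normalized solution satisfying the hypotheses of Theorem \ref{general}, and let $Z$ be its locus. The image $G$ of $\GG$ in $\operatorname{Aut}\g$ is a minimal group. By Lemma \ref{constr}(ii), the monodromy lies in $\GG$ everywhere on $Z$. So we have a multivalued map $\mu:Z\to G^n$, whose value on the solution is rich.

The eigenvalues of the $A_i$, and hence of the $M_i$, are constant on $Z$. The elements of $G$ with given eigenvalues on $\g$ form finitely many $G^\circ$-conjugacy classes \cite{Ri1}. Together with Lemma \ref{test}, this shows that a branch of $\mu$ takes its general values in one variety $X=X(h)$ with $h$ rich. Large tuples have closed orbits \cite{Ri2} and trivial stabilizers under conjugation by $G^\circ$, so $X/G^\circ$ is a manifold. By (\ref{dimX}) and semicontinuity of rank, its dimension $d'$ satisfies
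$$d'\ge d\geq N(m)-2m^2>0 .$$
Write $[\mu]$ for the class of $\mu$ in $X/G^\circ$. By Corollary \ref{transfer} and Proposition \ref{several} with $r=0$, the map $(u,[\mu])$ is a submersion at a general point of $Z$.

Let $F$ be the field of rational functions on $Z$ that are locally functions of $(u,[\mu])$. It is a subfield of the field $\C(Z)$ generated by the solution.

\begin{lm}\label{field}
$F$ is a differential field of transcendence degree $d'$ over $\C(u)$.
\end{lm}

\begin{proof}
The Schlesinger flows preserve $\mu$, so $F$ is a differential field. Clearly its transcendence degree is at most $d'$.

Let $B$ be a small product chart for the submersion $(u,[\mu])$. Let $R\subset B\times B$ be the connected manifold of pairs with the same image. A pair lies in $R$ if and only if the two systems have the same poles, and the monodromy group of their direct sum lies in a conjugate of $\GG\times_G\GG$ by an element of $1\times\GG^\circ$. By Lemma \ref{constr}(i), $R$ is the trace on $B\times B$ of a countable union of constructible sets. By Baire's theorem, the Zariski closure of $R$ has the same dimension as $R$.

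Hence the fibre of $(u,[\mu])$ through a general $p\in B$ is an open piece of an algebraic subvariety, which depends algebraically on $p$. Its Chow coordinates provide $n+d'$ independent algebraic functions on $Z$ that are constant on the fibres. The foliation by fibres does not depend on the branch of $\mu$. So all conjugates of these functions are also constant on the fibres, and their minimal polynomials over $\C(Z)$ have coefficients in $F$.
\end{proof}

Any solution $y$ with locus $Z$, in any differential field, determines a copy of $F$ inside $\C(u)(y)$. Call a normalized solution \emph{subordinate} to $Z$ in either of two cases: its residue vanishes at some $u_i$ with $h_i\ne1$, or $G=PGL_m$ and its size is less than $m$.

\begin{prop}\label{indep}
Let $y_1,\dots,y_k$ be solutions in a differential field, whose loci $Z_1,\dots,Z_k$ are as above, with maps $\mu_j$ and fields $F_j$. Let $w$ be a finite collection of solutions subordinate to $Z_1$, and let $\hat Z$ be the locus of $(y_1,\dots,y_k,w)$.

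(i) If $\mu_1$ and $\mu_j$ are isomorphic at general points of $\hat Z$, then $F_1$ and $F_j$ have the same algebraic closure.

(ii) If this happens for no $j\ge2$, then $F_1$ is algebraically independent of $F_2\cdots F_k(w)$ over $\C(u)$.
\end{prop}

\begin{proof}
In case (i), each of $[\mu_1]$ and $[\mu_j]$ is locally a function of the other, since there are finitely many isomorphisms up to conjugation by the identity component. By Lemma \ref{field}, the differentials of $F_1$ and of $F_j$ span the same space at a general point of $\hat Z$. This proves (i).

In case (ii), apply Corollary \ref{transfer} to $\hat Z$ and to the map formed by $\mu_1,\dots,\mu_k$ and the full monodromy of $w$. The variety $\hat Z$ dominates each $Z_j$. So the part over $X$ of the closure of the image satisfies the hypotheses of Proposition \ref{several}: the $\mu_j$, $j\ge2$, are of type (1), and the members of $w$ are of type (2) or (3).

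At a very general point of $\hat Z$, Theorem \ref{twist} now gives tangent vectors along which $\mu_1$ moves in an arbitrary direction of $X$, while $u$, $\mu_2,\dots,\mu_k$ and the matrices $w$ are constant. Hence the differentials of a transcendence basis of $F_1$ over $\C(u)$ are independent modulo those of $u$, $F_2,\dots,F_k$ and $w$.
\end{proof}

\begin{lm}\label{dichotomy}
Let a solution $y$ with locus $Z$, a finite (possibly empty) collection $w$ of subordinate solutions, and a differential field $L\supset\C(u)$ lie in a common differential field. If $F$ is not algebraic over $L$, then $\trdeg LF(w)/L(w)=d'$.
\end{lm}

\begin{proof}
We may assume $L$ algebraically closed. Put
$$e=\trdeg L(w)/L,\qquad\delta=\trdeg LF(w)/L(w).$$
The $k$-th tensor power of $L(y,w)$ over $L$ is a differential domain. Its fraction field contains $k$ copies $(y_j,w_j)$ of $(y,w)$, algebraically independent over $L$. Since $F$ is not algebraic over $L$, no two of the copies $F_j$ have the same algebraic closure. Applying Proposition \ref{indep} to each $F_j$ in turn, we get
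$$\trdeg F_1\cdots F_k(w_1,\dots,w_k)/\C(u)\ge k(d'+e).$$
The algebraic relations of $(y,w)$ over $L$ are defined over a subfield of some finite transcendence degree $c$ over $\C(u)$. So the left side is at most $c+k(\delta+e)$. Letting $k\to\infty$ gives $\delta\ge d'$.
\end{proof}

\subsection{Proofs of the main theorems.}\

\smallskip
\noindent{\bf Proof of Theorems \ref{main} and \ref{general}.}
In Theorem \ref{main} we take $\g=\mathfrak{sl}_m$ and $G=PGL_m$, and the two definitions of $d$ agree. Suppose that the solution belongs to a tower of the stated kind. Adjoin the variable $b$ and normalize all the solutions involved, as in Section \ref{norm}. This only adds steps $(\mathrm B)$, and turns the solutions in the steps $(\mathrm C_i)$ and $(\mathrm D_m)$ into subordinate ones. So $F$ is contained in the last field of a tower, and is not algebraic over the first. Take a step $L\subset L'$ such that $F$ is algebraic over $L'$ but not over $L$.

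By Lemma \ref{dichotomy}, $\trdeg LF/L=d'\ge d$, so the step is not of type $(\mathrm A_d)$. By the same lemma, it is not generated by a subordinate solution.

So the step is of type $(\mathrm B)$. Replace $L$ by its algebraic closure. Let $L''$ be a copy of $L'$ over $L$, algebraically independent over $L$ of $L'$ and the solution. Then $F$ is not algebraic over $L''$. The field $L'L''$ is generated over $L''$ by finitely many constants. For a linear system these are the entries of the ratio of the two fundamental matrices, and in general this is the defining property of strongly normal extensions.

A constant $c$ is the same as a solution of size one, with residues $c$ and $-c$ at two poles and zero at the others. Such a solution is subordinate. By Lemma \ref{dichotomy}, $F$ is not algebraic over $L'L''$, a contradiction. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{classical}.}
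The algebra $\Lie\GG/\mathfrak r$ has fewer than $m$ simple ideals. By Theorem \ref{general}, at most $mN(m)$ of the $M_i$ act non-trivially on it. The kernel of this action is a normal subgroup of $\GG$ with solvable identity component. If $\GG^\circ$ is irreducible, then it is reductive and its derived group is irreducible. The kernel centralizes this derived group, so it consists of scalars. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{relations}.}
By non-resonance, $A_i$ and $M_i$ have conjugacy classes of the same dimension. The residues form an irreducible tuple with sum zero, and stay in fixed conjugacy classes. Such tuples modulo conjugation form a variety of dimension $d$. Hence $\trdeg\mathcal T/\C(u)\le d$.

The traces determine an irreducible tuple up to conjugation. So $[\mu]$ is locally a function of the poles and the traces, and $F$ is algebraic over $\mathcal T(b)$. By Lemma \ref{field} we get $d'=d$, and the fields $F$ and $\mathcal T(b)$ have the same algebraic closure. This gives (i), and (ii) is Lemma \ref{dichotomy} with $w$ empty.

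For (iii), recall that the automorphisms of $PGL_m$ are generated by conjugations and the inverse transpose. If two representations are neither isomorphic nor dual, they form a large tuple in $PGL_m\times PGL_m$. By Lemma \ref{test} this persists at general points of the joint locus. So the ``if'' part follows from Proposition \ref{indep}(ii). If two of them are isomorphic or dual, this persists on the joint locus by Lemma \ref{constr}(ii), and Proposition \ref{indep}(i) applies. \qed

\subsection{An example.}\label{example}

The bound $N(m)$ cannot be independent of $m$. Take $n=m$, in the notation of the Introduction, and the Jordan--Pochhammer initial data
$$A_i^0=E_iB,\qquad B_{jk}=a_k+\rho\,\delta_{jk},$$
where $E_1,\dots,E_m$ are the diagonal matrix units. For very general $a_k$ and $\rho$, the monodromy group is irreducible and generated by semisimple pseudo-reflections of infinite order (see \cite{TB}). Hence it is Zariski dense in $GL_m$.

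Each of the $m+1$ residues has a conjugacy class of dimension $2m-2$, so the reduced phase space has dimension
$$(m+1)(2m-2)-2(m^2-1)=0.$$
Therefore $A_i(u)=g(u)A_i^0g(u)^{-1}$ with $\det g=1$. The equations (\ref{sch}) determine $g^{-1}\partial g/\partial u_j$ uniquely as rational functions of $u$. So this solution is classical, although its monodromy is dense and none of its $m+1$ monodromy matrices is scalar. Thus $N(m)\ge m+2$. It would be interesting to know whether a bound linear in $m$ suffices.

\begin{thebibliography}{99}

\bibitem{Ban} I.~Banerjee. Monodromy action on character varieties for Lefschetz pencils. arXiv:2608.01700.

\bibitem{BM} S.~Bronstein and A.~Maret. Tykhyy's conjecture on finite mapping class group orbits. arXiv:2409.04379.

\bibitem{CL} S.~Cantat and F.~Loray. Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation. {\em Ann. Inst. Fourier}, 59:2927--2978, 2009.

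\bibitem{DM0} B.~Dubrovin and M.~Mazzocco. Monodromy of certain Painlev\'e-VI transcendents and reflection groups. {\em Invent. Math.}, 141:55--147, 2000.

\bibitem{DM} B.~Dubrovin and M.~Mazzocco. On the reductions and classical solutions of the Schlesinger equations. arXiv:math/0610327.

\bibitem{EMO} A.~Eskin, S.~Mozes and H.~Oh. On uniform exponential growth for linear groups. {\em Invent. Math.}, 160:1--30, 2005.

\bibitem{FJM} J.~Freitag, R.~Jaoui and R.~Moosa. When any three solutions are independent. {\em Invent. Math.}, 230:1249--1265, 2022.

\bibitem{FV} M.~Fried and H.~V\"olklein. The inverse Galois problem and rational points on moduli spaces. {\em Math. Ann.}, 290:771--800, 1991.

\bibitem{GL} P.~Gavrylenko and O.~Lisovyy. Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions. arXiv:1608.00958.

\bibitem{Gol} W.~Goldman. Invariant functions on Lie groups and Hamiltonian flows of surface group representations. {\em Invent. Math.}, 85:263--302, 1986.

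\bibitem{GT} A.~Salehi Golsefidy and N.~Tamam. Closure of orbits of the pure mapping class group in the character variety. Preprint, 2024.

\bibitem{Jim} M.~Jimbo. Monodromy problem and the boundary condition for some Painlev\'e equations. {\em Publ. RIMS}, 18:1137--1161, 1982.

\bibitem{Kol} E.~R. Kolchin. {\em Differential algebra and algebraic groups}. Academic Press, 1973.

\bibitem{LLL} Y.~H.~J. Lam, A.~Landesman and D.~Litt. Finite braid group orbits on $SL_2$-character varieties. arXiv:2308.01376.

\bibitem{LL} A.~Landesman and D.~Litt. Canonical representations of surface groups. {\em Ann. of Math.}, 199:823--897, 2024.

\bibitem{Lau} M.~Laurent. \'Equations diophantiennes exponentielles. {\em Invent. Math.}, 78:299--327, 1984.

\bibitem{LT} O.~Lisovyy and Yu.~Tykhyy. Algebraic solutions of the sixth Painlev\'e equation. {\em J. Geom. Phys.}, 85:124--163, 2014.

\bibitem{Litt} D.~Litt. Motives, mapping class groups, and monodromy. arXiv:2409.02234.

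\bibitem{Mal} B.~Malgrange. Sur les d\'eformations isomonodromiques I. In {\em Mathematics and Physics}, Progr. Math. 37. Birkh\"auser, 1983.

\bibitem{Maz} M.~Mazzocco. The geometry of the classical solutions of the Garnier systems. {\em Int. Math. Res. Not.}, no.~12:613--646, 2002.

\bibitem{Miw} T.~Miwa. Painlev\'e property of monodromy preserving deformation equations and the analyticity of $\tau$ functions. {\em Publ. RIMS}, 17:703--721, 1981.

\bibitem{NP} J.~Nagloo and A.~Pillay. On algebraic relations between solutions of a generic Painlev\'e equation. arXiv:1112.2916.

\bibitem{PX} D.~Pickrell and E.~Xia. Ergodicity of mapping class group actions on representation varieties, II. {\em Transform. Groups}, 8:397--402, 2003.

\bibitem{Ri1} R.~W. Richardson. Conjugacy classes in Lie algebras and algebraic groups. {\em Ann. of Math.}, 86:1--15, 1967.

\bibitem{Ri2} R.~W. Richardson. Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups. {\em Duke Math. J.}, 57:1--35, 1988.

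\bibitem{St} R.~Steinberg. {\em Endomorphisms of linear algebraic groups}. Mem. Amer. Math. Soc. 80, 1968.

\bibitem{TB} K.~Takano and E.~Bannai. A global study of Jordan--Pochhammer differential equations. {\em Funkcial. Ekvac.}, 19:85--99, 1976.

\bibitem{Um} H.~Umemura. Second proof of the irreducibility of the first differential equation of Painlev\'e. {\em Nagoya Math. J.}, 117:125--171, 1990.

\bibitem{Vyu} I.~Vyugin. Expansions for solutions of the Schlesinger equation at a singular point. arXiv:1212.2176.

\bibitem{Wat} H.~Watanabe. Birational canonical transformations and classical solutions of the sixth Painlev\'e equation. {\em Ann. Scuola Norm. Sup. Pisa}, 27:379--425, 1998.

\end{thebibliography}

\end{document}
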